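\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Navier-Stokes equations]{Invariant regions and the vanishing viscosity limit for viscous polytropic fluids with constant or degenerate viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional isentropic Navier-Stokes equations with adiabatic exponent $\gamma>1$ and physical viscosity $\eps\rho^\delta$, where $\delta=0$ or $\gamma-1\le\delta\le\gamma$. We prove that they have the invariant regions of the Euler equations, once the velocity is replaced by a suitable average over the past of each particle. For arbitrarily large data this gives $L^\infty$ bounds on the density and the velocity which are uniform in the viscosity and in time. As a consequence, the vanishing viscosity limit holds for all bounded initial data, vacuum included, and produces a bounded solution of the Euler equations. In the degenerate case the limit satisfies the entropy inequalities for all convex generating functions.
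\end{abstract}

\maketitle

\section{Introduction}

The Chapman-Enskog expansion of the Boltzmann equation produces the Navier-Stokes equations as a small correction to the Euler equations, with a viscosity that is a power of the temperature \cite{chap}. For an isentropic polytropic gas this becomes a power of the density, and plane waves are governed by
\begin{equation}\label{NS}
\begin{cases}
\rho_t+(\rho u)_x=0,\\[4pt]
(\rho u)_t+(\rho u^2+P)_x=\eps(\rho^\delta u_x)_x .
\end{cases}
\end{equation}
We consider the Cauchy problem with initial data
\begin{equation}\label{data}
(\rho,u)|_{t=0}=(\rho_0(x),u_0(x)),\quad x\in\R .
\end{equation}

Here $\rho$ is the density, $u$ is the velocity, $\eps>0$ measures the size of the viscosity, and the pressure is normalized to
$$P=\rho^\gamma/\gamma,\quad \gamma>1 .$$
The value $\delta=0$ gives the classical model with constant viscosity. The value $\delta=1$ gives the plane waves of the three-dimensional system of Zhu \cite{zhu} with viscosities $\mu=\alpha\rho$, $\lambda=E\rho$ and constant $E$; for $\gamma=2$ it is the viscous shallow water system. Inverse power molecular forces lead to $\delta=(\frac12+b)(\gamma-1)$, with $b=0$ for hard spheres, $b=\frac12$ for Maxwell molecules and $b=2$ for an ionized gas; see \cite{CLZ}.

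When $\eps=0$, the basic a priori estimate comes from the Riemann invariants. Put
$$\theta=\frac{\gamma-1}{2},\quad c=\rho^\theta\ \ (\text{sound speed}),\quad F=F(\rho)=\frac{\rho^\theta}{\theta}.$$
The regions $\{F+u\le Q_+,\ F-u\le Q_-\}$ are invariant for the Euler equations, and also for their approximation by artificial viscosity \cite{CCS}. The existence theory of bounded entropy solutions \cite{DiP,DCL,LPT,LPS} is built on this fact. The physical viscosity destroys it. For example, if $F+u$ is constant initially, then its time derivative at $t=0$ is $\eps\rho^{-1}(\rho^\delta u_x)_x$, which has no sign. Whether large solutions of \eqref{NS} are nevertheless bounded uniformly in $\eps$ has been a basic question since the work of DiPerna \cite{DiP}.

When the viscosity is constant, global smooth solutions were obtained by Kanel' \cite{Kanel}; see also Hoff \cite{Hoff}. The bounds in these works degenerate as $\eps\to0$. Chen-Perepelitsa \cite{CP} identified two obstacles to the inviscid limit: the absence of invariant regions, and the absence of a sign for the dissipation of convex entropies. They bypassed both by working with finite energy solutions. Their limit is not known to be bounded, even for bounded data.

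When the viscosity depends on the density, local regular solutions with far field vacuum were constructed in \cite{zhu}, and the inviscid limit of regular solutions before singularities form was studied in \cite{GLZ}. For spherically symmetric flows, global regularity and implosion are treated in \cite{CZZ} and \cite{CLZ}. In one dimension, global existence for fixed $\eps$ is proved in \cite{MV,CDNP,BH}, and the finite energy limit in \cite{HPW}. The inviscid limit to small shocks and to small $BV$ solutions was established in \cite{KV,CKV} by relative entropy methods. To our knowledge, no $L^\infty$ bound uniform in $\eps$ has been obtained for general large data, for any value of $\delta$.

In this paper we prove such bounds when
\begin{equation}\label{range}
\delta=0,\quad\text{or}\quad \gamma-1\le\delta\le\gamma .
\end{equation}
This covers constant viscosity for every $\gamma>1$, the linear viscosity of \cite{zhu} for $1<\gamma\le2$, and the monatomic gas with $\frac12\le b\le2$. For $\delta>0$ we also remove the second obstacle.

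We write $|f|_\infty=\|f\|_{L^\infty}$ and $f^+=\max(f,0)$, and we set
\begin{equation}\label{kernel}
k(r)=\frac{e^{-r}}{\sqrt{\pi r}},\quad K(r)=\int_r^\infty k(r')\dd r',\quad \kappa=\rho^{\gamma-\delta},\quad v=u+\eps\rho^{\delta-2}\rho_x .
\end{equation}
The function $v$ is the effective velocity (cf. \cite{Kanel,BD}), and $v_0$ denotes its initial value.

\begin{definition}[\textbf{Smooth solutions and the averaged velocity}]\label{d1}\ \\[2pt]
A solution of \eqref{NS} on $[0,T]\times\R$ is called smooth if $\log\rho$, $u$ and all their derivatives are bounded. Along the particle path $X(t)$ issued from $x_0$, its clock $s$ and its averaged velocity $U$ are
\begin{equation}\label{defU}
\begin{split}
s(t)&=\frac1\eps\int_0^t\kappa(t',X(t'))\dd t',\\
U(t,X(t))&=\int_0^t k\big(s(t)-s(t')\big)\,u(t',X(t'))\dd s(t')+K(s(t))\,v_0(x_0).
\end{split}
\end{equation}
\end{definition}

Since $\int_0^\infty k=1$, $U$ is a mean value of the past velocities of the particle. Away from vacuum it is taken over a time of order $\eps$.

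When $\delta>0$ we shall assume the one-sided conditions
\begin{equation}\label{H}
\eps\,\partial_xu_0\le\frac1\gamma\rho_0^{\gamma-\delta},\quad \eps\,\partial_xv_0\le\frac1\gamma\rho_0^{\gamma-\delta}.
\end{equation}
The first of them comes from \cite{CDNP}. No condition is needed when $\delta=0$. In both cases we define $\rho^\sharp(x)\ge\rho_0(x)$ and three constants by
\begin{equation}\label{sharp}
\int_1^{\rho^\sharp/\rho_0}\varrho^{\gamma-\delta-2}\dd\varrho=\eps\rho_0^{\delta-\gamma}(\partial_xv_0)^+,\quad
Q_\pm=\sup_{\R}\big(F(\rho^\sharp)\pm v_0\big),\quad Q=\max(Q_+,Q_-).
\end{equation}
For $\delta=0$ the integral diverges at infinity, so $\rho^\sharp$ exists. Under \eqref{H} it exists and satisfies $\rho^\sharp\le\frac{\gamma}{\gamma-1}\rho_0$, because the integrand is at least $\varrho^{-2}$.

Our main result is the following.

\begin{theorem}[\textbf{Invariant regions and uniform bounds}]\label{th1}\ \\[2pt]
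Let $\gamma>1$, $\eps>0$ and \eqref{range} hold. Let $(\rho,u)$ be a smooth solution of \eqref{NS}-\eqref{data} on $[0,T]\times\R$, and assume \eqref{H} if $\delta>0$. Then on $[0,T]\times\R$,
\begin{equation}\label{region}
F(\rho)+U\le Q_+,\quad F(\rho)-U\le Q_- .
\end{equation}
Moreover,
\begin{equation}\label{bounds}
F(\rho)\le\frac{Q_++Q_-}{2},\quad -Q_-\le v\le Q_+,\quad
|u|\le\begin{cases}2Q&\text{if }\delta>0,\\ |u_0|_\infty+C(\gamma,Q)&\text{if }\delta=0.\end{cases}
\end{equation}
\end{theorem}

\begin{remark}\label{r1}
Fix smooth data with $\inf\rho_0>0$, of any size. Then \eqref{H} holds for all small $\eps$, and
$$Q_\pm\to\sup_\R\big(F(\rho_0)\pm u_0\big)\quad\text{as }\eps\to0 .$$
So the constants in \eqref{region} converge to those of the Euler equations. Under \eqref{H}, the bounds \eqref{bounds} depend only on $\gamma$ and $|(\rho_0,u_0,v_0)|_\infty$. They involve neither $\eps$, nor $T$, nor a lower bound of the density, nor the energy, which may be infinite.
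\end{remark}

\begin{remark}
For plane waves of the three-dimensional system, the transverse velocity solves a linear parabolic equation without zero order term, and obeys the maximum principle. Hence the whole velocity field is bounded uniformly in the viscosity.
\end{remark}

\begin{corollary}[\textbf{Global solutions with uniform bounds}]\label{co1}\ \\[2pt]
Let \eqref{range} hold. Let $\rho_0>0$ and $u_0$ be smooth and periodic, and assume \eqref{H} if $\delta>0$. Then \eqref{NS}-\eqref{data} has a unique global smooth periodic solution, and \eqref{region}-\eqref{bounds} hold for all $t\ge0$.
\end{corollary}

Global existence by itself is essentially known \cite{Kanel,MV,CDNP}; the bounds are the new part.

Next we turn to the inviscid limit. Let $\chi(\zeta)$ be the probability density on $(-1,1)$ proportional to $(1-\zeta^2)^{\frac{3-\gamma}{2(\gamma-1)}}$. For $g\in C^2(\R)$ put
\begin{equation}\label{pair}
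\eta(u,F)=\int_{-1}^1g(u+F\zeta)\chi(\zeta)\dd\zeta,\quad q(u,F)=\rho c\int_{-1}^1\zeta g(u+F\zeta)\chi(\zeta)\dd\zeta .
\end{equation}
The pairs $(\rho\eta,\rho u\eta+q)$ are the weak entropy pairs of the Euler equations \cite{LPT}. The choices $g(\xi)=1,\ \xi,\ \xi^2/2$ give the mass, the momentum and the energy.

\begin{definition}[\textbf{Bounded solutions of the Euler equations}]\label{d2}\ \\[2pt]
Let $(\rho,u)\in L^\infty((0,\infty)\times\R)$ with $\rho\ge0$. Consider the inequality
\begin{equation}\label{entropy}
\iint\big(\rho\eta\,\varphi_t+(\rho u\eta+q)\varphi_x\big)\dd x\dd t+\int\rho_0\,\eta(u_0,F(\rho_0))\,\varphi(0,x)\dd x\ge0
\end{equation}
for all $0\le\varphi\in C_c^\infty([0,\infty)\times\R)$. We call $(\rho,u)$ an admissible weak solution if \eqref{entropy} holds for $g=\pm1,\pm\xi,\xi^2$. We call it an entropy solution if \eqref{entropy} holds for every convex $g\in C^2(\R)$.
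\end{definition}

Let $\rho_0,u_0\in L^\infty(\R)$ with $\rho_0\ge0$. By an \emph{approximation} of $(\rho_0,u_0)$ we mean a family of smooth data $(\rho_0^\eps,u_0^\eps)$, satisfying \eqref{H} if $\delta>0$, such that the functions $\rho_0^\eps,\rho^{\sharp,\eps},u_0^\eps,v_0^\eps$ are uniformly bounded and
\begin{equation}\label{approx}
\rho_0^\eps,\ \rho^{\sharp,\eps}\to\rho_0,\quad u_0^\eps,\ v_0^\eps\to u_0\quad\text{in }L^1_{loc}(\R)\ \text{ as }\eps\to0 .
\end{equation}

\begin{theorem}[\textbf{Vanishing viscosity limit in $L^\infty$}]\label{th2}\ \\[2pt]
Let \eqref{range} hold, and let $\rho_0,u_0\in L^\infty(\R)$ with $\rho_0\ge0$.
\begin{itemize}
\item[(A)] There is an approximation by periodic data, with periods tending to infinity, such that $\limsup_{\eps\to0}Q_\pm^\eps\le\operatorname{ess\,sup}\big(F(\rho_0)\pm u_0\big)$.
\item[(B)] Let $(\rho^\eps,u^\eps)$ be global smooth solutions of \eqref{NS} whose data form an approximation of $(\rho_0,u_0)$. Then they are uniformly bounded, and along a subsequence $(\rho^\eps,\rho^\eps u^\eps)\to(\rho,\rho u)$ a.e. The limit is an admissible weak solution of the Euler equations, and
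$$F(\rho)\pm u\le\limsup_{\eps\to0}Q_\pm^\eps\quad\text{a.e. on }\{\rho>0\}.$$
\item[(C)] If $\gamma-1\le\delta\le\gamma$, the limit is an entropy solution.
\end{itemize}
\end{theorem}

\begin{remark}
We do not treat the exponents $0<\delta<\gamma-1$, which include hard spheres, nor flows that depend on more than one space variable. For $\delta=0$ we do not know whether (C) holds.
\end{remark}

The idea of the proof is as follows. Along each particle path $v=(1+\partial_s)^{-1}u$, and $U=Ju$, where $J=(1+\partial_s)^{-1/2}$ is the square root of this relaxation. In the mass coordinate $y$, and for $\delta>0$, we shall find that
\begin{equation}\label{idea}
\partial_tJF+\rho c\,U_y\le0,\quad \partial_tJU+\rho c\,F_y=0 .
\end{equation}
This is the Euler system, with one equation relaxed to an inequality and with $\partial_t$ replaced by $\partial_tJ$. The viscous term has disappeared. The operator $\partial_tJ$ is a derivative of fractional type, which obeys a maximum principle and a convexity inequality. These two properties of such operators are well known; see \cite{CGL,CC}. The main point is that the clock depends on the particle, so $J$ does not commute with $\partial_y$. We show that the commutator has a favourable sign.

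In Section 2 we collect some lemmas on the operator $J$. Theorem \ref{th1} is proved in Section 3, Corollary \ref{co1} in Section 4, and Theorem \ref{th2} in Section 5.

\section{Preliminary}

Let $\nu=-k'>0$. We shall use the elementary facts
\begin{equation}\label{facts}
\int_0^\infty e^{-\lambda r}k(r)\dd r=\frac1{\sqrt{1+\lambda}},\quad k*k=e^{-r},\quad k+k'=-\frac{k}{2r},\quad K\le k .
\end{equation}
The last one holds because $e^rk(r)$ is decreasing. Also $K(0)=1$ and $\int_0^\infty K=\frac12$.

By a \emph{history} we mean a function $f$ on $(-\infty,S]$ which equals a constant $f_-$ for $s<0$, is absolutely continuous on $[0,S]$, and is $C^1$ on $(0,S]$. It may jump at $s=0$. Writing $\Delta_rf=f(s)-f(s-r)$, we define
$$
Jf(s)=\int_0^\infty k(r)f(s-r)\dd r,\quad \Phi f(s)=\int_0^\infty\Delta_rf\,\nu(r)\dd r,\quad \Gamma f(s)=\int_0^\infty(\Delta_rf)^2\nu(r)\dd r .
$$

\begin{lemma}\label{basic}
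If $f$ is a history, then so is $Jf$, and $Jf(0)=(Jf)_-=f_-$. For $0<s\le S$,
\begin{align}
Jf(s)&=f(s)-K(s)\big(f(0)-f_-\big)-\int_0^sK(r)f'(s-r)\dd r,\label{J}\\
\Phi f(s)&=(Jf)'(s)=k(s)\big(f(0)-f_-\big)+\int_0^sk(r)f'(s-r)\dd r.\label{Phi}
\end{align}
If $f$ is vector valued and $\eta$ is a convex $C^1$ function, then
\begin{equation}\label{convex}
\Phi\big(\eta(f)\big)\le\nabla\eta(f)\cdot\Phi f .
\end{equation}
Finally, in the norm of $L^2(0,S)$,
\begin{equation}\label{L2}
\|Jf-f\|\le\|f'\|+|f(0)-f_-|,\quad\text{and}\quad \|Jf\|\le\|f\|\ \text{ if }f_-=0 .
\end{equation}
\end{lemma}
\begin{proof}
Differentiating $Jf=f_-+\int_0^sk(r)(f(s-r)-f_-)\dd r$ gives the second equality in \eqref{Phi}. The first one, and \eqref{J}, follow by integration by parts. Inequality \eqref{convex} is the integral of $\Delta_r\eta(f)\le\nabla\eta(f(s))\cdot\Delta_rf$ against $\nu$. The bounds \eqref{L2} follow from \eqref{J} and Young's inequality for convolutions.
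\end{proof}

The next lemma gives the sign of the commutator when $\delta>0$.

\begin{lemma}\label{hardy}
Let $G\in C^2[0,s]$ with $G(0)=0$, and let $\omega>0$ be nonincreasing on $[0,s]$. Then
$$\int_0^s\omega(r)\,r^{-1/2}\,G'\Big(G'-\frac{G}{2r}\Big)\dd r\ge0 .$$
\end{lemma}
\begin{proof}
Write $G=rh$. Then $G'(G'-\frac G{2r})=\frac12h^2+\frac32rhh'+r^2h'^2$. Hence for $0<R\le s$,
$$\int_0^Rr^{-1/2}G'\Big(G'-\frac G{2r}\Big)\dd r=\int_0^R\Big(\frac18r^{-1/2}h^2+r^{3/2}h'^2\Big)\dd r+\frac34R^{1/2}h(R)^2\ge0 .$$
It remains to note that $\omega$ is a positive superposition of the functions $\mathbf 1_{(0,R)}$.
\end{proof}

For $\delta=0$ a sign is not enough, and we need a lower bound with a good constant.

\begin{lemma}\label{quarter}
Let $v$ be a history which is smooth on $[0,S]$ and has $v_-=v(0)$. Let $\psi=v'$ on $[0,S]$, $\psi_-=0$, and $U=J(v+\psi)$. Then for $0<s\le S$,
\begin{equation}\label{N0}
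\mathcal N_0:=\int_0^\infty k(r)\,\psi(s-r)\Big(\psi(s-r)-\frac{\Delta_rv}{2r}\Big)\dd r\ \ge\ \frac14\,\Gamma U(s).
\end{equation}
\end{lemma}
\begin{proof}
\underline{Step 1}. We first replace the history by an exponential sum
$$v(s-r)=\text{const}+\sum_ic_ie^{-\lambda_ir},\quad r\ge0,\quad \lambda_i>0,$$
with $\psi=v'$ and $U=J(v+\psi)$. Both sides of \eqref{N0} are then quadratic forms in $(c_i)$. For a pair of exponents $\lambda,\lambda'$ put
$$a=\sqrt{1+\lambda},\quad b=\sqrt{1+\lambda'},\quad d=\sqrt{1+\lambda+\lambda'} ,$$
so that $d^2=a^2+b^2-1$ and $d-a=\lambda'/(d+a)$. By \eqref{facts} and integration by parts,
$$\mathcal N_0=\int_0^\infty k(r)\,(\psi+\psi')(s-r)\,\Delta_rv\dd r .$$
So the kernel of $\mathcal N_0$ is the symmetrization of $\lambda a^2(\frac1a-\frac1d)$, namely
$$\frac{\lambda\lambda'}{2d}\Big(\frac a{d+a}+\frac b{d+b}\Big).$$
Since $U(s-r)=\text{const}+\sum_ic_i\sqrt{1+\lambda_i}\,e^{-\lambda_ir}$ and $\int_0^\infty(1-e^{-\lambda r})\nu\dd r=\lambda/a$, the kernel of $\Gamma U$ is
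$$ab\Big(\frac\lambda a+\frac{\lambda'}b-\frac{\lambda+\lambda'}d\Big)=\frac{\lambda\lambda'}{d}\Big(\frac b{d+a}+\frac a{d+b}\Big).$$
Let $\Sigma=a+b+d$ and $D=a+b-d-1$. One checks that
$$2(d+a)(d+b)=\Sigma^2-1,\quad D=\frac{2(a-1)(b-1)}{\Sigma-1},\quad 4ab-1=(2a-1)(2b-1)+D+(\Sigma-1).$$
Therefore the kernel of $4\mathcal N_0-\Gamma U$ equals
\begin{equation}\label{SOS}
\begin{split}
&\frac{2\lambda\lambda'}{d(\Sigma^2-1)}\Big(d(a+b-d)+4ab-1\Big)\\
&\qquad=2\lambda\lambda'\Big(\frac{D+1}{\Sigma^2-1}+\frac{(2a-1)(2b-1)+D}{d(\Sigma^2-1)}+\frac1{d(\Sigma+1)}\Big).
\end{split}
\end{equation}

\underline{Step 2}. Positive semidefinite kernels on $(0,\infty)$ are closed under sums, integrals and, by Schur's theorem, products. They include all kernels $f(\lambda)f(\lambda')$ with $f$ real. They include $1/d$ and $e^{-\zeta d}$ for $\zeta>0$, because these are Laplace transforms of positive measures evaluated at $\lambda+\lambda'$. Hence they include
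$$\frac1{\Sigma\pm1}=\int_0^\infty e^{\mp\zeta}\,e^{-\zeta a}e^{-\zeta b}\,e^{-\zeta d}\dd\zeta,$$
and then also $D$. So every term on the right of \eqref{SOS} is positive semidefinite. This proves \eqref{N0} for exponential sums.

\underline{Step 3}. For the given history, the function $r\mapsto e^r\psi(s-r)$ is bounded, compactly supported, and continuous except at $r=s$. By the Weierstrass theorem there are polynomials $p_n$, uniformly bounded on $[0,1]$, such that
$$\psi_n(s-r):=e^{-r}p_n(e^{-r})\to\psi(s-r)\quad\text{for a.e. }r>0 .$$
Let $v_n(s-r)=v_-+\int_r^\infty\psi_n(s-r')\dd r'$ and $U_n=J(v_n+\psi_n)$. By dominated convergence, the left sides of \eqref{N0} converge, and $U_n\to U$ pointwise on $(-\infty,s]$. Fatou's lemma gives $\Gamma U(s)\le\liminf\Gamma U_n(s)$, and \eqref{N0} follows.
\end{proof}

The last lemma is the compactness theorem of DiPerna, Ding-Chen-Luo, Lions-Perthame-Tadmor and Lions-Perthame-Souganidis.

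\begin{lemma}\cite{DiP,DCL,LPT,LPS}\label{compact}
Let $\gamma>1$, and let $(\rho^\eps,u^\eps)$ be bounded in $L^\infty((0,\infty)\times\R)$ with $\rho^\eps\ge0$. Suppose that for every $g\in C^2(\R)$ the distributions $(\rho\eta)_t+(\rho u\eta+q)_x$, evaluated at $(\rho^\eps,u^\eps)$, lie in a compact subset of $H^{-1}_{loc}$. Then a subsequence of $(\rho^\eps,\rho^\eps u^\eps)$ converges a.e.
\end{lemma}

\section{Invariant regions and uniform bounds}

In this section we prove Theorem \ref{th1}. Its statement is invariant under the change of variables $(t,x)\mapsto(t/\eps,x/\eps)$, so we take $\eps=1$. The reflection $(x,u)\mapsto(-x,-u)$ preserves the hypotheses and exchanges $Q_+$ and $Q_-$.

\subsection{Reformulation}
We use the mass coordinate $y$, defined by $\mathrm dy=\rho\dd x-\rho u\dd t$. In Sections 3 and 4, $\partial_t$ is taken at fixed $y$, and $\partial_y$ at fixed $t$. Let $H=\rho^\delta/\delta$ if $\delta>0$, and $H=\log\rho$ if $\delta=0$. Then \eqref{NS} becomes
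\begin{equation}\label{lag}
H_t=-\rho^{1+\delta}u_y,\quad u_t+P_y=(\rho^{1+\delta}u_y)_y .
\end{equation}
Since $v=u+H_y$ and $P_y=\kappa H_y$, the function $\psi=u-v$ satisfies
\begin{equation}\label{veq}
H_y=-\psi,\quad v_t=-P_y=\kappa\psi .
\end{equation}

The clock is $s(t,y)=\int_0^t\kappa\dd t'$. On each particle we regard all functions as functions of $s$, so that $\partial_t=\kappa\partial_s$, and $f(s-r)$ denotes an earlier value on the same particle. We turn them into histories by prescribing
\begin{equation}\label{past}
u_-=v_-=v_0,\quad \rho_-=\rho^\sharp .
\end{equation}
Then \eqref{defU} says that $U=Ju$. By \eqref{veq} we have $v_s+v=u$. Together with $k*k=e^{-r}$ and \eqref{Phi}, this gives
\begin{equation}\label{JU}
JU=v,\quad \Phi U=v_s=\psi .
\end{equation}
Finally, let $\beta=\rho^{\theta-\delta}$, and let $B$ be a primitive of $\rho^{\gamma-\delta-2}$ with respect to $\rho$. Note that
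\begin{equation}\label{rel}
\frac{\mathrm dF}{\mathrm dH}=\frac{\mathrm dB}{\mathrm dF}=\beta,\quad \kappa=\rho c\,\beta,\quad u_y=-B_s,\quad B(\rho^\sharp)-B(\rho_0)=(\partial_yv_0)^+ .
\end{equation}
The last identity is the definition \eqref{sharp} of $\rho^\sharp$.

\begin{lemma}[\textbf{Equations for $U$ and $F$}]\label{system}
For $t>0$,
\begin{equation}\label{sys}
\beta\,\Phi U+F_y=0,\quad \Phi B+U_y\le-(\gamma-\delta)\,\mathcal N,
\end{equation}
where
\begin{equation}\label{N}
\mathcal N=\int_0^sk(r)\,\psi(s-r)\Big(G'(r)-\frac{G(r)}{2r}\Big)\dd r,\quad G(r)=\int_0^r(\rho^{-\delta}\psi)(s-r')\dd r' .
\end{equation}
\end{lemma}
\begin{proof}
The first relation follows from $F_y=\beta H_y$, \eqref{veq} and \eqref{JU}. For the second one, we write \eqref{J} as
$$U=u-K(s)(u_0-v_0)-\int_0^tK(s-s')\,u_t(t',y)\dd t',\quad s=s(t,y),\quad s'=s(t',y),$$
and differentiate in $y$. This is legitimate since $k(s-s')|s_y-s'_y|\le C(t-t')^{1/2}$, with $C$ depending on the solution. We obtain $U_y=I_1+I_2$, where $I_2$ collects the terms in which the derivative falls on the clock.

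By \eqref{J} applied to $u_y$, and then by \eqref{Phi}, \eqref{rel} and $K\le k$,
\begin{equation*}
\begin{split}
I_1&=\int_0^sk(r)\,u_y(s-r)\dd r+K(s)\,\partial_yv_0\\
&=-\Phi B-k(s)(\partial_yv_0)^++K(s)\,\partial_yv_0\le-\Phi B .
\end{split}
\end{equation*}

Next, $\kappa_y=-(\gamma-\delta)\rho^{-\delta}\kappa\psi$ by \eqref{veq}, so
$$s_y-s'_y=\int_{t'}^t\kappa_y\dd t''=-(\gamma-\delta)\,G(s-s').$$
Since $u_s=\psi+\psi_s$ and $u_0-v_0=\psi(0)$, we get
\begin{equation*}
\begin{split}
I_2&=k(s)\,s_y\,(u_0-v_0)+\int_0^tk(s-s')(s_y-s'_y)\,u_t\dd t'\\
&=-(\gamma-\delta)\Big(k(s)G(s)\psi(0)+\int_0^sk(r)G(r)\,(\psi+\psi_s)(s-r)\dd r\Big).
\end{split}
\end{equation*}
We integrate the term with $\psi_s$ by parts. The boundary term at $r=s$ cancels $k(s)G(s)\psi(0)$, and the one at $r=0$ vanishes because $kG=O(r^{1/2})$. Hence
$$I_2=-(\gamma-\delta)\int_0^s\big(kG'+(k+k')G\big)\psi(s-r)\dd r=-(\gamma-\delta)\,\mathcal N$$
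by \eqref{facts}.
\end{proof}

\subsection{A priori estimates}
We begin with the total pressure
$$\Pi=P-\rho^{1+\delta}u_y=P+H_t .$$
Up to its sign this is the active potential of \cite{CDNP}, and the following maximum principle is due to that paper.

\begin{lemma}[\textbf{Estimates for $\Pi$}]\label{active}
If $\delta>0$, then $\Pi\ge0$, and $e^s\rho^\delta$ is nondecreasing in $s\ge0$ on every particle.
\end{lemma}
\begin{proof}
We have $u_t=-\Pi_y$ and $u_y=-\rho^{-1-\delta}H_t$. Equating the two resulting expressions for $u_{ty}$, and using $P_t=\kappa H_t$, we find
\begin{equation}\label{Pi}
\Pi_t-\rho^{1+\delta}\Pi_{yy}=\rho^{-\delta}(\Pi-P)\big((1+\delta)\Pi-(1+\delta-\gamma)P\big).
\end{equation}
The right side is the sum of a bounded multiple of $\Pi$ and of $(1+\delta-\gamma)\rho^{-\delta}P^2\ge0$. By \eqref{H}, $\Pi\ge0$ initially, so $\Pi\ge0$ by the maximum principle. Then $\partial_s\log P=H_t/P\ge-1$, and $\partial_s\log\rho^\delta\ge-\delta/\gamma\ge-1$.
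\end{proof}

\begin{lemma}[\textbf{Inequalities for the Riemann invariants}]\label{riemann}
Let $W_\pm=F\pm U$ and $t>0$. If $\delta>0$, then
\begin{equation}\label{Fineq}
\beta\,\Phi F+U_y\le0,
\end{equation}
and consequently
\begin{equation}\label{W1}
\beta\,\Phi W_\pm\pm\partial_yW_\pm\le0 .
\end{equation}
If $\delta=0$, then
\begin{equation}\label{W0}
\theta\int_0^\infty\Big(F(s-r)\,\Delta_rW_\pm+\frac12(\Delta_rW_\pm)^2\Big)\nu(r)\dd r\pm\partial_yW_\pm\le0 .
\end{equation}
\end{lemma}
\begin{proof}
\underline{Step 1}. Let $\delta>0$. In \eqref{N} we have $\psi(s-r)=\rho^\delta(s-r)G'(r)$. The weight $\omega(r)=e^{-r}\rho^\delta(s-r)$ is nonincreasing on $[0,s]$ by Lemma \ref{active}. So $\mathcal N\ge0$ by Lemma \ref{hardy}. Since $\delta\ge\gamma-1>\theta$, $\beta$ is decreasing in $F$, that is, $B$ is a concave function of $F$. Hence $\Phi B\ge\beta\,\Phi F$ by \eqref{convex}. As $\delta\le\gamma$, the second relation in \eqref{sys} gives \eqref{Fineq}. Adding or subtracting the first relation gives \eqref{W1}.

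\underline{Step 2}. Let $\delta=0$. Now $\beta=\theta F$ and $B=\theta F^2/2$ up to a constant, so
$$\Phi B=\theta F\,\Phi F-\frac\theta2\,\Gamma F .$$
Here $G(r)=\Delta_rv$, so $\mathcal N$ is the form $\mathcal N_0$ of Lemma \ref{quarter}. Therefore
$$\gamma\,\mathcal N\ge\frac\gamma4\,\Gamma U\ge\frac\theta2\,\Gamma U ,$$
and \eqref{sys} yields
$$\theta F\,\Phi W_\pm\pm\partial_yW_\pm\le\frac\theta2\big(\Gamma F-\Gamma U\big).$$
To obtain \eqref{W0}, we insert the identities
$$(\Delta_rF)^2-(\Delta_rU)^2=\Delta_rW_\pm\,\big(2\Delta_rF-\Delta_rW_\pm\big),\quad F(s)-\Delta_rF=F(s-r).\qedhere$$
\end{proof}

\begin{lemma}[\textbf{The invariant region}]\label{inv}
We have $W_\pm\le Q_\pm$ on $[0,T]\times\R$.
\end{lemma}
\begin{proof}
We treat $W=W_+$; the other case is identical. This function is bounded and continuous on $[0,T]\times\R$. Its initial value $F(\rho_0)+v_0$ and its past value $F(\rho^\sharp)+v_0$ are at most $Q_+$.

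Suppose that $\sup W>Q_++h$ for some $h>0$. For small $\lambda>0$, the function $W-\lambda\sqrt{1+y^2}$ attains its maximum over $[0,T]\times\R$ at a point where $W\ge Q_++h$. At this point $t>0$ and $|W_y|\le\lambda$. Moreover $\Delta_rW\ge0$ for $0<r\le s$, and $\Delta_rW\ge h$ for $r>s$. Since $\int_s^\infty\nu=k(s)$ and $F>0$, Lemma \ref{riemann} gives
$$\beta\,k(s)\,h\le\lambda\quad\text{if }\delta>0,\qquad \frac\theta2\,k(s)\,h^2\le\lambda\quad\text{if }\delta=0 .$$
For the given smooth solution, $\beta$ and $k(s)$ are bounded below on $(0,T]\times\R$. So we reach a contradiction as $\lambda\to0$.
\end{proof}

Adding the two inequalities gives $F\le(Q_++Q_-)/2\le Q$. They also show that $-Q_-\le U\le Q_+$, including for $s<0$. Since $v=JU$, we conclude that
\begin{equation}\label{vb}
F\le Q,\quad -Q_-\le v\le Q_+ .
\end{equation}
It remains to bound the velocity itself. Let $e=\rho^{\gamma-1}/(\gamma(\gamma-1))$ be the internal energy, and note that $2e=\theta F^2/\gamma\le Q^2$.

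\begin{lemma}[\textbf{Estimates for $u$ when $\delta>0$}]\label{u1}
If $\delta>0$, then $u\le2Q$.
\end{lemma}
\begin{proof}
Fix $t$. By Lemma \ref{active} and \eqref{veq},
$$u_y\le\frac1\gamma\rho^{\gamma-1-\delta},\quad e_y=-\frac1\gamma\rho^{\gamma-1-\delta}\psi .$$
Let $I$ be a component of the set $\{y:u>Q_+\}$. On $I$ we have $0<u-Q_+\le\psi$, so $\frac12(u-Q_+)^2+e$ is nonincreasing there. If $I$ has a finite left end, then $u=Q_+$ at that point. Otherwise $\liminf_{y\to-\infty}(u-Q_+)=0$, because $H$ is bounded and $H_y\le-(u-Q_+)$ on $I$. In both cases $(u-Q_+)^2\le2\sup e\le Q^2$ on $I$.
\end{proof}

\begin{lemma}[\textbf{Estimates for $u$ when $\delta=0$}]\label{u0}
If $\delta=0$, then $u\le|u_0|_\infty+C(\gamma,Q)$.
\end{lemma}
\begin{proof}
By \eqref{lag} and \eqref{veq},
\begin{equation}\label{ueq}
u_t-\rho u_{yy}=\rho\,(u-v)(c^2-u_y).
\end{equation}
We shall add to $u$ a barrier comparable to $c^2$. To avoid the uncontrolled derivative $v_y$, we first correct $H=\log\rho$. Let $M\ge2(1+\theta)Q$ be a constant, and put
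$$\widetilde f(y)=M\int_0^{1/M}f(y+\zeta)\dd\zeta,\quad \widehat H=H+\int_0^{1/M}(1-M\zeta)\,v(t,y+\zeta)\dd\zeta .$$
From \eqref{lag} and \eqref{veq} we get
$$\widehat H_y=\widetilde v-u,\quad \widehat H_t=-\rho u_y+P-\widetilde P .$$
By \eqref{vb}, $|\widehat H-H|\le Q/(2M)$ and $|\widetilde v_y|\le2QM$. Since $\widetilde P\ge0$ and $c\le\theta Q$, it follows that
$$\widehat H_t-\rho\widehat H_{yy}=P-\widetilde P-\rho\,\widetilde v_y\le\rho\,(\theta^2Q^2+2QM).$$
The function $\Lambda=e^{2\theta\widehat H}$ satisfies $c^2/2\le\Lambda\le2c^2$ and
$$\Lambda_y=-2\theta\Lambda\,(u-\widetilde v),\quad \Lambda_t-\rho\Lambda_{yy}\le2\theta\rho\Lambda\,(\theta^2Q^2+2QM).$$

Let $Y=u+\Lambda$, so that $u_y=Y_y+2\theta\Lambda(u-\widetilde v)$. Where $u\ge M$, both $u-v$ and $u-\widetilde v$ lie between $u/2$ and $2u$. So there \eqref{ueq} gives
$$Y_t-\rho Y_{yy}+\rho(u-v)Y_y\le\rho\Lambda\Big(4u-\frac\theta2u^2+2\theta(\theta^2Q^2+2Qu)\Big).$$
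We fix $M=M(\gamma,Q)$ so large that the right side is negative for all $u\ge M$. Since $\Lambda\le2\theta^2Q^2$, $Y$ is a bounded subsolution on the set $\{Y>M+2\theta^2Q^2\}$. The maximum principle gives
$$u\le Y\le\max(M,|u_0|_\infty)+2\theta^2Q^2 .\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Lemma \ref{inv} is \eqref{region}, and the bounds on $\rho$ and $v$ were derived from it above. Lemmas \ref{u1}-\ref{u0} give the upper bound of $u$, and the lower bound follows by reflection. \qed

\section{Existence of global solutions}

\begin{proof}[Proof of Corollary \ref{co1}]
Again we take $\eps=1$. A unique local smooth periodic solution exists by the classical theory \cite{Nash}. As long as it exists, $\rho$, $u$ and $v$ are bounded by Theorem \ref{th1}.

If $\delta>0$, Lemma \ref{active} gives $(\log\rho)_t\ge-\kappa/\gamma\ge-C$. If $\delta=0$, the right side of \eqref{Pi} is $(\Pi-P)(\Pi+(\gamma-1)P)$, which is nonnegative where $\Pi\le-(\gamma-1)\sup P$. So $\Pi\ge-C$, and again $(\log\rho)_t=\Pi-P\ge-C$.

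Thus on bounded time intervals $\log\rho$ and $\rho_y=\rho^{1-\delta}(v-u)$ are bounded. Multiplying the second equation of \eqref{lag} by $u_{yy}$, we obtain $u\in L^\infty_tH^1\cap L^2_tH^2$, hence $u_y\in L^2_tL^\infty$. The usual energy estimates then bound all higher Sobolev norms, and the solution continues for all time.
\end{proof}

\section{The vanishing viscosity limit}

In this section we prove Theorem \ref{th2}. We restore $\eps$ and return to the Eulerian variables, unless the mass coordinate is mentioned. The first lemma is an exact entropy inequality for the viscous system.

\begin{lemma}\label{viscent}
Assume the hypotheses of Theorem \ref{th1} with $\delta>0$, and let $g\in C^2(\R)$ be convex. Then for all $0\le\varphi\in C_c^\infty([0,T)\times\R)$,
\begin{equation}\label{vent}
\iint\Big(\rho\,J[\eta(U,F)]\,(\varphi_t+u\varphi_x)+q(U,F)\varphi_x\Big)\dd x\dd t+\int\rho_0\,\eta(v_0,F(\rho^\sharp))\,\varphi(0,x)\dd x\ge0 .
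\end{equation}
\end{lemma}
\begin{proof}
By scaling we may take $\eps=1$. By \eqref{pair}, $\eta$ is a convex function of $(u,F)$. Also $\eta_F=\int\zeta g'(u+F\zeta)\chi\dd\zeta\ge0$, because $g'$ is nondecreasing and $\chi$ is even. Moreover,
$$q_u=\rho c\,\eta_F,\quad q_F=\rho c\,\eta_u .$$
The first identity is immediate. The second follows by integration by parts, from $((1-\zeta^2)\chi)'=-\frac{1+\theta}{\theta}\zeta\chi$ and $\frac{\mathrm d}{\mathrm dF}\log(\rho c)=\frac{1+\theta}{\theta F}$.

In the mass coordinate, \eqref{sys} and \eqref{Fineq} multiplied by $\rho c$ are exactly \eqref{idea}. Hence by \eqref{Phi} and \eqref{convex},
\begin{equation*}
\begin{split}
\partial_tJ[\eta(U,F)]&=\kappa\,\Phi[\eta(U,F)]\le\kappa\,(\eta_u\Phi U+\eta_F\Phi F)\\
&\le-\rho c\,(\eta_uF_y+\eta_FU_y)=-\partial_yq(U,F).
\end{split}
\end{equation*}
The function $J[\eta(U,F)]$ is continuous up to $t=0$, where it equals $\eta(v_0,F(\rho^\sharp))$. We multiply by $\varphi$, integrate by parts and change back to the Eulerian variables.
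\end{proof}

Now let $(\rho^\eps,u^\eps)$ be as in Theorem \ref{th2}(B). We drop the superscript where no confusion can arise. By Theorem \ref{th1}, the functions $\rho,u,v,U$ are bounded uniformly in $\eps$. Below, $C$ is independent of $\eps\le1$.

\begin{lemma}\label{local}
For every $g\in C^2(\R)$ and every compact set $\mathcal K\subset[0,\infty)\times\R$,
\begin{gather}
\eps\iint_{\mathcal K}\rho^\delta(u_x^2+F_x^2)\dd x\dd t\le C,\label{diss}\\
\iint_{\mathcal K}\rho\kappa\Big(|U-u|^2+\big|J[\eta(U,F)]-\eta(u,F)\big|^2\Big)\dd x\dd t\le C\eps .\label{close}
\end{gather}
\end{lemma}
\begin{proof}
\underline{Step 1}. The energy identity and the Bresch-Desjardins identity \cite{BD} read
\begin{align}
\big(\rho(\tfrac12u^2+e)\big)_t+\big(\rho u(\tfrac12u^2+e)+Pu-\eps\rho^\delta uu_x\big)_x&=-\eps\rho^\delta u_x^2,\label{en}\\
\big(\rho(\tfrac12v^2+e)\big)_t+\big(\rho u(\tfrac12v^2+e)+Pu\big)_x&=-\eps\rho^\delta F_x^2 .\nonumber
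\end{align}
We multiply both by the square of a cut-off function of $x$ and integrate. The term $\eps\rho^\delta uu_x$ is absorbed by Young's inequality, and all other terms on the left are bounded. This gives \eqref{diss}.

\underline{Step 2}. Let $\mathcal K\subset[0,T]\times\R$. Since $u$ and $\rho$ are uniformly bounded, the particle paths that meet $\mathcal K$ stay in a fixed compact set for $t\le T$, and they carry a bounded mass. Along them,
$$\rho\kappa\dd x\dd t=\eps\dd s\dd y,\quad \rho\kappa\,v_s^2=\eps^2\rho^\delta F_x^2,\quad \rho\kappa\,F_s^2=\eps^2\rho^\delta u_x^2 .$$
So by \eqref{diss}, $\iint(v_s^2+F_s^2)\dd s\dd y\le C$ on the union of these paths.

On each particle we have $u-v=v_s$, $U-v=J(u-v)+(Jv-v)$, and
$$J[\eta(U,F)]-\eta(u,F)=J[\eta(U,F)-\eta(v,F)]+(J-1)\eta(v,F)+\eta(v,F)-\eta(u,F).$$
By \eqref{L2}, in the norm of $L^2(0,s(T))$,
$$\|U-u\|+\big\|J[\eta(U,F)]-\eta(u,F)\big\|\le C\big(\|v_s\|+\|F_s\|+1\big).$$
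Squaring and integrating in $y$ gives \eqref{close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
\underline{Step 1}. Proof of (A). For $n\ge1$, restrict the two functions $F(\rho_0)\pm u_0+\frac1n$ to $[-n,n)$, extend them periodically, and mollify them at the scale $1/n$. The results are the functions $F\pm u$ of smooth periodic data with $F\ge1/n$. These data are uniformly bounded and converge to $(\rho_0,u_0)$ in $L^1_{loc}$. They satisfy
$$\sup(F\pm u)\le\operatorname{ess\,sup}\big(F(\rho_0)\pm u_0\big)+\frac1n .$$
For fixed $n$, \eqref{H} holds for small $\eps$, while $v_0-u_0\to0$ and $\rho^\sharp/\rho_0\to1$ uniformly as $\eps\to0$. It suffices to let $n=n(\eps)\to\infty$ slowly enough. The corresponding solutions are global by Corollary \ref{co1}.

\underline{Step 2}. Proof of (B). The compactness argument follows \cite{CP}, and is simpler here because of the uniform bounds. For $g\in C^2(\R)$, and with $\eta,q$ evaluated at $(u,F)$,
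$$(\rho\eta)_t+(\rho u\eta+q)_x=(\eps\rho^\delta\eta_uu_x)_x-\eps\rho^\delta u_x(\eta_{uu}u_x+\eta_{uF}F_x).$$
By \eqref{diss}, the first term on the right tends to zero in $H^{-1}_{loc}$ and the second is bounded in $L^1_{loc}$. The left side is bounded in $W^{-1,\infty}$. By Murat's lemma \cite{Murat} it is compact in $H^{-1}_{loc}$. Lemma \ref{compact} then gives a subsequence with $(\rho^\eps,\rho^\eps u^\eps)\to(\rho,\rho u)$ a.e. and boundedly, where we set $u=0$ on $\{\rho=0\}$.

Since $\eps\rho^\delta u_x\to0$ in $L^2_{loc}$, we can pass to the limit in \eqref{NS} and in \eqref{en}, using \eqref{approx} for the initial data. So the limit is an admissible weak solution.

By \eqref{close}, along a further subsequence,
\begin{equation}\label{ae}
U^\eps\to u,\quad J[\eta(U^\eps,F^\eps)]\to\eta(u,F)\quad\text{a.e. on }\{\rho>0\}.
\end{equation}
The first convergence and \eqref{region} give the stated bounds on $F(\rho)\pm u$.

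\underline{Step 3}. Proof of (C). Fix a convex $g$, and let $\eps\to0$ in \eqref{vent}. All integrands are uniformly bounded. On $\{\rho>0\}$ they converge by \eqref{ae}. On $\{\rho=0\}$ they tend to zero, since they are bounded by $C\rho^\eps$. The initial term converges by \eqref{approx}. Hence \eqref{entropy} holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} D. Bresch and B. Desjardins, Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model, \textit{Commun. Math. Phys.}, \textbf{238} (2003), 211-223.

\bibitem{BH} C. Burtea and B. Haspot, New effective pressure and existence of global strong solution for compressible Navier-Stokes equations with general viscosity coefficient in one dimension, \textit{Nonlinearity}, \textbf{33} (2020), 2077-2105.

\bibitem{chap} S. Chapman and T. Cowling, \textit{The Mathematical Theory of Non-uniform Gases}, 3rd ed., Cambridge University Press, 1970.

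\bibitem{CKV} G. Chen, M.-J. Kang and A. Vasseur, From Navier-Stokes to BV solutions of the barotropic Euler equations, arXiv:2401.09305.

\bibitem{CLZ} G.-Q. Chen, L. Liu and S. Zhu, Development of implosions of solutions to the three-dimensional degenerate compressible Navier-Stokes equations, arXiv:2603.10141.

\bibitem{CP} G.-Q. Chen and M. Perepelitsa, Vanishing viscosity limit of the Navier-Stokes equations to the Euler equations for compressible fluid flow, \textit{Comm. Pure Appl. Math.}, \textbf{63} (2010), 1469-1504.

\bibitem{CZZ} G.-Q. Chen, J. Zhang and S. Zhu, Global regular solutions of the degenerate compressible Navier-Stokes equations with large initial data of spherical symmetry, arXiv:2512.18545.

\bibitem{CCS} K. Chueh, C. Conley and J. Smoller, Positively invariant regions for systems of nonlinear diffusion equations, \textit{Indiana Univ. Math. J.}, \textbf{26} (1977), 373-392.

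\bibitem{CGL} B. Cockburn, G. Gripenberg and S.-O. Londen, On convergence to entropy solutions of a single conservation law, \textit{J. Differential Equations}, \textbf{128} (1996), 206-251.

\bibitem{CDNP} P. Constantin, T. Drivas, H. Nguyen and F. Pasqualotto, Compressible fluids and active potentials, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, \textbf{37} (2020), 145-180.

\bibitem{CC} A. C\'ordoba and D. C\'ordoba, A maximum principle applied to quasi-geostrophic equations, \textit{Commun. Math. Phys.}, \textbf{249} (2004), 511-528.

\bibitem{DCL} X. Ding, G.-Q. Chen and P. Luo, Convergence of the Lax-Friedrichs scheme for isentropic gas dynamics I, II, \textit{Acta Math. Sci.}, \textbf{5} (1985), 415-472; G.-Q. Chen, III, \textit{Acta Math. Sci.}, \textbf{6} (1986), 75-120.

\bibitem{DiP} R. DiPerna, Convergence of the viscosity method for isentropic gas dynamics, \textit{Commun. Math. Phys.}, \textbf{91} (1983), 1-30.

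\bibitem{GLZ} Y. Geng, Y. Li and S. Zhu, Vanishing viscosity limit of the Navier-Stokes equations to the Euler equations for compressible fluid flow with vacuum, \textit{Arch. Ration. Mech. Anal.}, \textbf{234} (2019), 727-775.

\bibitem{Hoff} D. Hoff, Global solutions of the equations of one-dimensional, compressible flow with large data and forces, and with differing end states, \textit{Z. Angew. Math. Phys.}, \textbf{49} (1998), 774-785.

\bibitem{HPW} F. Huang, R. Pan, T. Wang, Y. Wang and X. Zhai, Vanishing viscosity limit for isentropic Navier-Stokes equations with density-dependent viscosity, arXiv:1009.3978.

\bibitem{Kanel} Ya. Kanel', On a model system of equations of one-dimensional gas motion, \textit{Differential Equations}, \textbf{4} (1968), 374-380.

\bibitem{KV} M.-J. Kang and A. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier-Stokes systems, \textit{Invent. Math.}, \textbf{224} (2021), 55-146.

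\bibitem{LPS} P.-L. Lions, B. Perthame and P. Souganidis, Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates, \textit{Comm. Pure Appl. Math.}, \textbf{49} (1996), 599-638.

\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, Kinetic formulation of the isentropic gas dynamics and $p$-systems, \textit{Commun. Math. Phys.}, \textbf{163} (1994), 415-431.

\bibitem{MV} A. Mellet and A. Vasseur, Existence and uniqueness of global strong solutions for one-dimensional compressible Navier-Stokes equations, \textit{SIAM J. Math. Anal.}, \textbf{39} (2008), 1344-1365.

\bibitem{Murat} F. Murat, L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$, \textit{J. Math. Pures Appl.}, \textbf{60} (1981), 309-322.

\bibitem{Nash} J. Nash, Le probl\`eme de Cauchy pour les \'equations diff\'erentielles d'un fluide g\'en\'eral, \textit{Bull. Soc. Math. France}, \textbf{90} (1962), 487-497.

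\bibitem{zhu} S. Zhu, Existence results for viscous polytropic fluids with degenerate viscosity coefficients and vacuum, \textit{J. Differential Equations}, \textbf{259} (2015), 84-119.

\end{thebibliography}
\end{document}
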